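# Total variation rates for linear statistics of the planar Coulomb gas at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem in total variation for smooth bulk linear statistics of the two-dimensional Coulomb gas, at every inverse temperature $\beta>0$. For every regular potential, the centered statistic is within $N^{-1/2}\log N$ of its Gaussian limit, and within $N^{-3/4}(\log N)^{3/2}$ after standardization. On average over a segment of potentials the rate is $1/N$, and this order is exact for every $\beta\ne4$. For $\beta\le2$ we obtain $N^{-1}(\log N)^2$ for each potential. The bounds for a single potential extend to all mesoscopic scales.

The proof has two main ingredients. The first is a Stein inequality in which the remainder only has to vary slowly, rather than be small. The second is a family of discontinuous transports, which make the gas slip along a random line and control the anisotropy term without any free energy expansion.

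## 1. Introduction and statement of the results

### 1.1. Overview

Write $g(x):=-\log|x|$ on $\mathbb R^2=\mathbb C$. The *Coulomb gas* with $N$ particles, potential $V$ and inverse temperature $\beta>0$ is the probability measure
$$
\mathbf P(dx):=\frac1{Z}e^{-\beta\mathcal H(x)}\,dx,\qquad \mathcal H(x):=\sum_{i<j}g(x_i-x_j)+N\sum_{i}V(x_i).
$$
For $\beta=2$ and $V=|x|^2/2$ it is the spectrum of a Ginibre matrix. With $\mu$ the equilibrium measure, we study the linear statistic
$$
X:=\sum_{i=1}^N\xi(x_i)-N\int\xi\,d\mu
$$
of a smooth function $\xi$ supported in the bulk. We bound the total variation distance between $X-\mathbf EX$ and its Gaussian limit in three settings.

- (Theorem 1.1) For every $\beta$ and every $V$, it is $O(N^{-1/2}\log N)$.
- (Theorem 1.2) For every $\beta$, its average over the potentials $V+t\xi$ is $O(1/N)$. A matching lower bound holds if $\beta\neq4$.
- (Theorem 1.3) For $\beta\le2$ and every $V$, it is $O(N^{-1}(\log N)^2)$.

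Theorem 1.4 extends the first and third bounds to mesoscopic test functions.

### 1.2. Motivations

**Rates beyond dimension one.** For $\beta$-ensembles on the line, Angst, Herry, Malicet and Poly [AHMP24] obtained the rate $1/N$ in total variation, improving on the Wasserstein bounds of Lambert, Ledoux and Webb [LLW19]. They proposed that their form of Stein's method should apply to other Gibbs measures. The planar Coulomb gas is the natural next case.

**A remainder of order one.** Their method writes $X$ as a term in the range of the generator plus a remainder. The remainder is a quadratic statistic with kernel $(\psi(x)-\psi(y))/(x-y)$. On the line this kernel is smooth, and rigidity makes the remainder small.

In the plane the kernel is discontinuous on the diagonal. The remainder, called the *anisotropy*, then depends on the microscopic arrangement of the particles. Its natural bound is $O(1)$, the size of $X$ itself. No mixing estimate is available at low temperature, where crystalline order is expected.

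### 1.3. Statement of the main results

#### Assumption and notation

Let $\mu$ minimize $\frac12\iint g(x-y)\,d\mu\,d\mu+\int V\,d\mu$ among probability measures, and let $\Sigma$ be its support. It is characterized by the existence of a constant $c_V$ such that $\zeta:=g*\mu+V-c_V$ is nonnegative and vanishes on $\Sigma$. We use the standard hypotheses of [Ser23], with $V$ smooth.

**Assumption 1.** The potential $V$ is $C^\infty$ and $\liminf_{|x|\to\infty}V(x)/\log|x|>1$. The boundary of $\Sigma$ is $C^1$, and $\Delta V>0$ on $\Sigma$. For some $c>0$, $\zeta\ge c\min(\operatorname{dist}(\cdot,\Sigma)^2,1)$.

Then $\mu$ has density $\rho=\frac1{2\pi}\Delta V\,\mathbf 1_\Sigma$. The set $\Sigma$ need not be connected. Fix a nonzero real $\xi\in C_c^\infty$ supported in the interior of $\Sigma$, and set
$$
\sigma^2:=\frac1{2\pi\beta}\int|\nabla\xi|^2,\qquad m:=\frac1{2\pi}\Big(\frac1\beta-\frac14\Big)\int\Delta\xi\,\log\Delta V .
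$$

Throughout, $G$ is a standard Gaussian variable independent of the gas. We write $\mathbf{TV}$ for the total variation distance between laws, and $\|\cdot\|_p$ for the $L^p(\mathbf P)$ norm of a random variable, $1\le p<\infty$. Constants may depend on $\beta,V,\xi,p$, and $N$ is large.

#### Quantitative central limit theorems

**Theorem 1.1.** *For every $\beta>0$,*
$$
\mathbf{TV}(X,\ m+\sigma G)\le C\,\frac{(\log N)^{1/2}}{N^{1/4}},\tag{1.1}
$$
$$
\mathbf{TV}(X-\mathbf EX,\ \sigma G)\le C\,\frac{\log N}{N^{1/2}},\tag{1.2}
$$
$$
\mathbf{TV}\Big(\frac{X-\mathbf EX}{\sqrt{\operatorname{Var}X}},\ G\Big)\le C\,\frac{(\log N)^{3/2}}{N^{3/4}}.\tag{1.3}
$$

Next, choose $t_0>0$ with $t_0\|\Delta\xi\|_\infty\le\frac12\min_\Sigma\Delta V$. For $|t|\le t_0$, the potential $V_t:=V+t\xi$ has equilibrium measure $\mu_t=\mu+\frac t{2\pi}\Delta\xi\,dx$. It satisfies Assumption 1 with the same $\Sigma$ and $\zeta$. Let $d_N(t)$ be the left side of (1.2) for the potential $V_t$.

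**Theorem 1.2.** *For every $\beta>0$,*
$$
\int_{-t_0}^{t_0}d_N(t)\,dt\le\frac CN .
$$
*Moreover there is $c>0$ such that, for all $-t_0\le a<b\le t_0$,*
$$
\liminf_{N\to\infty}\ N\int_a^bd_N(t)\,dt\ \ge\ c\,\Big|\frac1\beta-\frac14\Big|\,(b-a).
$$

In particular, for each $N$ we have $d_N(t)\le\lambda/N$ outside a set of $t$ of measure at most $C/\lambda$.

**Theorem 1.3.** *If $0<\beta\le2$, then*
$$
\mathbf{TV}(X-\mathbf EX,\ \sigma G)\le C\,\frac{(\log N)^2}{N}.
$$

#### Mesoscopic scales

**Theorem 1.4.** *Let $\xi\in C_c^\infty(\mathbb R^2)$ be nonzero, and let $z_N$ stay in a compact subset of the interior of $\Sigma$. Suppose that $\ell=\ell_N\to0$ and $N_\ell:=N\ell^2\to\infty$. Then Theorems 1.1 and 1.3 hold for the test function $\xi((\cdot-z_N)/\ell)$, with $N_\ell$ in place of $N$ in all the bounds.*

**Remark 1.5.** We do not obtain the rate $1/N$ for each individual potential, and we do not claim that the rates of Theorem 1.1 are optimal. Test functions reaching $\partial\Sigma$ are not covered.

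### 1.4. Comparison with existing results

**Gaussian fluctuations.** For $\beta=2$, convergence in law is due to Rider and Virág [RV07] and to Ameur, Hedenmalm and Makarov [AHM15]. Higher cumulants are studied in [BLS26]. For general $\beta$, convergence in law was proved by Leblé and Serfaty [LS18] and by Bauerschmidt, Bourgade, Nikula and Yau [BBNY19]. Serfaty [Ser23] extended it down to the microscopic scale.

These general-$\beta$ proofs control the anisotropy through an expansion of the free energy, and they yield convergence of Laplace transforms. The localized expansion in [Ser23] has error $N^{3/4}$ up to logarithms. In that method this corresponds to a rate of about $N^{-1/8}$, to be compared with (1.1). The high-temperature phase was recently studied by Boursier and Leblé [BL26]. Theorems 1.1 and 1.2 have no restriction on $\beta$.

**Stronger modes of convergence.** The closest work is the local limit theorem of Leblé and Zeitouni [LZ21]. They bound the characteristic function of $X$ by $C(\omega^{-2}+N^{-1})$ for $|\omega|>1$, which does not control total variation. To our knowledge, convergence in total variation was not known for general $\beta$, even without a rate.

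**Stein's method.** The bound of [AHMP24] involves the size of the remainder. Theorem 2.1 involves only its derivative along the transport, and approximates $X$ by a Gaussian with a random mean. The idea of differentiating the anisotropy appears in [LZ21]. Approximation by Gaussian mixtures on the Wiener space is developed in [NNP16].

### 1.5. Outline of the proofs and plan of the paper

**Reduction to one random variable.** Section 2 proves the Stein inequality. Section 3 applies it to the Ward identity and obtains
$$
\mathbf{TV}(X,\,Y+\sigma G)\le C/N,
$$
where $Y$ is the full remainder. This step needs two commutator estimates, known from [LS18, Ser23, RS24]. We give a short proof by Harnack's inequality along a holomorphic motion, a device familiar from Astala's work [Ast94].

**Slips.** Section 4 shows that $Y-m$ is of order at most $N^{-1/4}(\log N)^{1/2}$. The variable $Y-m$ measures a shear stress in the gas, and smooth $\mu$-preserving transports test only part of this stress. We therefore deform one half-plane by an amount $s$ and leave the other fixed.

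A stress $\tau$ then releases an energy $s\tau N-Cs^2N$, while the cut costs $\sqrt N\log N$ on average over the line. Hence $\tau^2N\lesssim\sqrt N\log N$. This is Griffith's energy balance for cracks [Gri21]. The only substantial external input is the a priori bound on smooth statistics from [Ser23], which rests on the local laws of [AS21].

**Completion.** Section 5 proves the theorems. The upper bound in Theorem 1.2 comes from integrating a variance along a parameter, as in spin glass theory [GG98]. Theorem 1.3 uses an Efron–Stein inequality, proved by the trickle-down argument of [Opp18, ALOV19]. The related theory of Lorentzian polynomials was applied to one-dimensional ensembles with $\beta\le2$ in [Zha26].

## 2. Stein's method with a slow remainder

**Theorem 2.1.** *Let $X,Y,\Gamma_X,\Gamma_Y$ be integrable real random variables such that*
$$
\mathbf E[(X-Y)\varphi(X,Y)]=\mathbf E[\partial_x\varphi(X,Y)\,\Gamma_X+\partial_y\varphi(X,Y)\,\Gamma_Y]
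$$
*for every bounded $C^1$ function $\varphi$ with bounded derivatives. Let $G$ be a standard Gaussian independent of $Y$. Then for every $\sigma>0$,*
$$
\mathbf{TV}(X,\,Y+\sigma G)\le\frac2{\sigma^2}\big(\mathbf E|\Gamma_X-\sigma^2|+\mathbf E|\Gamma_Y|\big).
$$

*Proof.* By scaling, assume $\sigma=1$. It suffices to test against continuous $h:\mathbb R\to[0,1]$. Put $h_*(y):=\mathbf Eh(y+G)$, so that $|h_*'|\le\mathbf E|G|=\sqrt{2/\pi}$. Define
$$
\varphi(x,y):=\int_0^\infty\big(h(x-u)-h_*(y)\big)\,e^{(x-y)u-u^2/2}\,du .
$$
This function is $C^1$ and solves Stein's equation
$$
\partial_x\varphi-(x-y)\varphi=h(x)-h_*(y).
$$

For $x\le y$, the formula gives $|\varphi|\le\sqrt{\pi/2}$ and $|(x-y)\varphi|\le1$, hence $|\partial_x\varphi|\le2$. Differentiating in $y$ gives
$$
|\partial_y\varphi|\le\int_0^\infty\big(u+\sqrt{2/\pi}\big)e^{-u^2/2}\,du=2 .
$$
The integral defining $\varphi$ vanishes when taken over all $u\in\mathbb R$. So $\varphi$ is also minus the integral over $u<0$, which gives the same bounds for $x\ge y$.

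Finally, the hypothesis gives
$$
\mathbf Eh(X)-\mathbf Eh_*(Y)=\mathbf E\big[\partial_x\varphi\,(1-\Gamma_X)-\partial_y\varphi\,\Gamma_Y\big].\qquad\square
$$

**Lemma 2.2.** *Let $Y$ be independent of $G$, and write $\bar Y:=Y-\mathbf EY$. Then, with $C$ depending only on $\sigma$,*
$$
\mathbf{TV}(Y+\sigma G,\,m+\sigma G)\le C\,\mathbf E|Y-m|,\qquad \mathbf{TV}(\bar Y+\sigma G,\,\sigma G)\le C\operatorname{Var}Y,
$$
$$
\mathbf{TV}\big(\bar Y+\sigma G,\ (\sigma^2+\operatorname{Var}Y)^{1/2}G\big)\le C\,\mathbf E|\bar Y|^3 .
$$

*Proof.* Let $\phi$ be the density of $\sigma G$. Expand $\phi(\cdot-y)$ in $L^1$ with remainder of order one, two or three in $y$, and average over $y$. For the last bound, apply the expansion both to $\bar Y$ and to a centered Gaussian with the same variance. The terms up to order two agree, and $(\operatorname{Var}Y)^{3/2}\le\mathbf E|\bar Y|^3$. $\square$

## 3. The master equation for linear statistics

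### 3.1. Notation

Let $\nu:=\sum_i\delta_{x_i}-N\mu$ and $\nu(\varphi):=\int\varphi\,d\nu$. The symbol $\iint_{\neq}$ denotes integration off the diagonal. Expanding $\mathcal H$ around $\mu$ gives
$$
\mathcal H=\text{const}+F(\nu)+N\sum_i\zeta(x_i),\qquad F(\nu):=\frac12\iint_{\ne}g(x-y)\,d\nu(x)\,d\nu(y).\tag{3.1}
$$

Let $K$ be the support of $\xi$. All vector fields below are smooth and supported in $K$. For such a field $w$, viewed also as a complex function, set
$$
q_w(x,y):=\frac{w(x)-w(y)}{x-y},\qquad f_w:=-g*\operatorname{div}(\rho w),
$$
$$
A[w]:=\frac12\iint_{\ne}(w(x)-w(y))\cdot\nabla g(x-y)\,d\nu\,d\nu=-\frac12\operatorname{Re}\iint_{\ne}q_w\,d\nu\,d\nu .
$$
The function $f_w$ is smooth and bounded. Since $-\Delta g=2\pi\delta_0$, every smooth $\eta$ supported in $K$ equals $f_w$ for $w=\nabla\eta/(2\pi\rho)$.

### 3.2. Energy and commutator estimates

The first lemma is standard. We include the proof because we need its uniformity in the potential. Set
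$$
\mathcal E:=F(\nu)+\tfrac14N\log N+(1+2\pi\|\rho\|_\infty)N .
$$

**Lemma 3.1.**

*(a) We have $\mathcal E\ge N$. This remains true if, in $\nu$, the measure $\mu$ is replaced by any compactly supported probability measure with density at most $4\|\rho\|_\infty$.*

*(b) For smooth bounded $\varphi$, $|\nu(\varphi)|\le C\sqrt{\mathcal E}\,(\|\nabla\varphi\|_{L^2}+\|\nabla\varphi\|_\infty)$.*

*(c) $\|\mathcal E\|_p\le CN$.*

*Proof.* Let $\nu'$ be obtained by spreading each $\delta_{x_i}$ uniformly over the circle of radius $\varepsilon=N^{-1/2}$ around $x_i$. Suppose the background has density at most $M$. Superharmonicity of $g$ and the identity $\int\log_+(\varepsilon/|x|)\,dx=\pi\varepsilon^2/2$ give
$$
0\le\frac1{2\pi}\int|\nabla g*\nu'|^2=\iint g\,d\nu'd\nu'\le2F(\nu)+\tfrac12N\log N+\pi MN .
$$
This proves (a). For (b), use $|\nu(\varphi)-\nu'(\varphi)|\le\sqrt N\|\nabla\varphi\|_\infty$ and $\nu'(\varphi)=\frac1{2\pi}\int\nabla(g*\nu')\cdot\nabla\varphi$.

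For (c), write
$$
\mathbf Ee^{\beta\mathcal E}=\Big(\int e^{-\beta N\zeta}\Big)^N\Big/\int e^{-\beta\mathcal E-\beta N\sum\zeta(x_i)}\,dx .
$$
The numerator is at most $C^N$.

To bound the denominator, cut a square containing $\Sigma$ into at most $\lceil\sqrt N\rceil$ vertical strips. Choose them so that each has $\mu$-mass $k/N$ for some integer $k\le\lceil\sqrt N\rceil$. Cut each strip horizontally into rectangles of mass $1/N$. The resulting rectangles $R_1,\dots,R_N$ satisfy $\sum\operatorname{diam}R_i\le C\sqrt N$. With $\mu_i:=N\mu|_{R_i}$,
$$
\int F\,d\mu_1\cdots d\mu_N=-\frac12\sum_i\iint g\,d\mu_i\,d\mu_i\le\frac12\sum_i\log\operatorname{diam}R_i\le-\frac14N\log N+CN .
$$
Restrict the denominator to configurations with one particle in each rectangle. By Jensen's inequality it is at least $\|\rho\|_\infty^{-N}N!\,N^{-N}e^{-CN}$. Thus $\mathbf Ee^{\beta\mathcal E}\le e^{CN}$, which gives (c). $\square$

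**Lemma 3.2.** *If $w$ has Lipschitz constant $L$, then for every $k\ge1$,*
$$
\Big|\iint_{\ne}q_w^k\,d\nu\,d\nu\Big|\le4k(2L)^k\,\mathcal E .
$$

*Proof.* For complex $t$ with $|t|<1/(2L)$, the map $T_t:=\mathrm{id}+tw$ shrinks distances by a factor of at most two. So the image of $\mu$ has density at most $4\|\rho\|_\infty$. By Lemma 3.1(a), the function
$$
u(t):=\mathcal E+F((T_t)_\#\nu)-F(\nu)=\mathcal E-\frac12\operatorname{Re}\iint_{\ne}\log(1+tq_w)\,d\nu\,d\nu
$$
is positive. It is also harmonic in $t$.

If $u(0)+\operatorname{Re}\sum_{k\ge1}c_kt^k$ is positive on a disc of radius $r$, Carathéodory's form of Harnack's inequality gives $|c_k|\le2u(0)r^{-k}$. Here $|c_k|=\frac1{2k}|\iint_{\ne}q_w^k\,d\nu\,d\nu|$. $\square$

In particular,
$$
\Big\|\iint_{\ne}q_w^k\,d\nu\,d\nu\Big\|_2\le CN\qquad(k=1,2).\tag{3.2}
$$

### 3.3. The master equation

Define
$$
D_w:=\sum_iw(x_i)\cdot\nabla_{x_i},\qquad X_w:=\nu(f_w),\qquad Y_w:=\frac1{\beta N}\sum_i\operatorname{div}w(x_i)-\frac1NA[w].
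$$
Since $\zeta=0$ near $K$, (3.1) gives
$$
D_w\mathcal H=\iint_{\ne}w(x)\cdot\nabla g(x-y)\,d(\nu+N\mu)(x)\,d\nu(y)=A[w]+NX_w .
$$
Changing variables by the flow of $w$ and differentiating at time zero yields the Ward identity
$$
\mathbf E[(X_w-Y_w)\,f]=\frac1{\beta N}\,\mathbf E[D_wf].\tag{3.3}
$$
It holds for every bounded $f$ that is $C^1$ along the flow with bounded derivative. For fixed $N$, both $X_w$ and $Y_w$ are such functions; for $Y_w$ this follows from (3.5) below.

By (3.2), $\|Y_w\|_2\le C$. Taking $f=X_w$ in (3.3) gives $\|X_w\|_2^2\le C+C\|X_w\|_2$, and so
$$
\|\nu(f_w)\|_2\le C.\tag{3.4}
$$

From now on,
$$
\psi:=\frac{\nabla\xi}{2\pi\rho},\qquad Y:=Y_\psi,\qquad\text{so that }X=X_\psi .
$$

**Theorem 3.3.** *We have $\mathbf EX=\mathbf EY$, $\|Y\|_2\le C$, and*
$$
\mathbf{TV}(X,\,Y+\sigma G)\le\frac CN,\qquad|\operatorname{Var}X-\sigma^2-\operatorname{Var}Y|\le\frac CN .
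$$
*The constants are uniform over the potentials $V_t$, $|t|\le t_0$.*

*Proof.* Put $\Gamma_X:=D_\psi X/(\beta N)$ and $\Gamma_Y:=D_\psi Y/(\beta N)$. By (3.3) and the chain rule, Theorem 2.1 applies. First,
$$
\Gamma_X-\sigma^2=\frac1{\beta N}\,\nu(\psi\cdot\nabla\xi),
$$
which is $O(1/N)$ in $L^2$ by (3.4).

To compute $D_\psi A[\psi]$, transport both the particles and $\mu$ by the flow of $\psi$. The derivative of $q_\psi$ along the flow is $q_{\psi'}-q_\psi^2$, where $\psi':=(\psi\cdot\nabla)\psi$. The derivative of $\mu$ is $-\Delta\xi/2\pi$. Removing the contribution of $\mu$, we get
$$
D_\psi A[\psi]=A[\psi']+\frac12\operatorname{Re}\iint_{\ne}q_\psi^2\,d\nu\,d\nu-N\nu(b),\tag{3.5}
$$
where
$$
b(x):=\int(\psi(x)-\psi(y))\cdot\nabla g(x-y)\,\frac{\Delta\xi(y)}{2\pi}\,dy=-\psi\cdot\nabla\xi(x)+f_{\psi\Delta\xi/(2\pi\rho)}(x).
$$
By (3.2) and (3.4), $\|D_\psi A[\psi]\|_2\le CN$. Also $|D_\psi\sum_i\operatorname{div}\psi(x_i)|\le CN$. Hence $\|\Gamma_Y\|_2\le C/N$, and Theorem 2.1 gives the total variation bound.

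Taking $f=1$ in (3.3) gives $\mathbf EX=\mathbf EY$. Taking $f=X-\mathbf EX$ and $f=Y-\mathbf EY$, and adding, gives
$$
\operatorname{Var}X-\operatorname{Var}Y=\mathbf E\Gamma_X+\mathbf E\Gamma_Y=\sigma^2+O(1/N).
$$

All constants depend only on $\beta$, $\xi$, $\zeta$, $\Sigma$, $\|\rho\|_\infty$, and bounds on $1/\rho$ and on derivatives of $\rho$ near $K$. These are uniform in $t$. $\square$

## 4. Slip transports and the anisotropy

The goal of this section is the following estimate.

**Theorem 4.1.** *For every $p<\infty$, $\ \|Y-m\|_p\le CN^{-1/4}(\log N)^{1/2}$.*

### 4.1. Rigidity and decomposition into scales

Fix $r_0\in(0,1]$ such that the closed $100r_0$-neighborhood $K'$ of $K$ lies in the interior of $\Sigma$.

**Theorem 4.2** ([Ser23, Corollary 2.1]). *Let $K'$ be a compact subset of the interior of $\Sigma$. There are $\Lambda,c,C>0$ such that the following holds for large $N$. Let $r\ge\Lambda N^{-1/2}$, and let $\varphi$ be supported in a square of side $r$ contained in $K'$, with $r^k\|\nabla^k\varphi\|_\infty\le1$ for $k\le3$. Then $\mathbf Ee^{c|\nu(\varphi)|}\le C$.*

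In [Ser23] the centering uses the thermal equilibrium measure. Its density differs from $\rho$ by $O(1/N)$ on $K'$ (see Section 2.1 there), which changes $\nu(\varphi)$ by $O(1)$.

**Scales and seminorms.** Let $r_j:=2^{-j}r_0$, and let $J$ be the largest integer with $r_J\ge\Lambda N^{-1/2}$. Thus $r_J\asymp N^{-1/2}$ and $J\le C\log N$. Put
$$
\mathcal Z_j:=\{z\in r_j\mathbb Z^2:\operatorname{dist}(z,K)\le10r_0\},\qquad|\mathcal Z_j|\asymp r_j^{-2}.
$$
Let $\mathcal B_k(r,z)$ be the set of complex $\varphi\in C_c^\infty(B(z,r))$ with $r^i\|\nabla^i\varphi\|_\infty\le1$ for $i\le k$. For $H$ an open half-plane or the whole plane, define
$$
\mathsf M(r,z):=\sup_{\mathcal B_6(r,z)}|\nu(\varphi)|,\qquad\mathsf n(z):=1+\#\{i:x_i\in B(z,r_J)\},
$$
$$
\mathsf M_H(r,z):=\sup_{\mathcal B_9(r,z)}|\nu(\mathbf 1_H\varphi)|+\sup_{\mathcal B_9(r,z)}|\nu(\mathbf 1_{H^c}\varphi)| .
$$
If $\partial H$ misses $B(z,r)$, then $\mathsf M_H(r,z)\le\mathsf M(r,z)$.

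Fix a smooth cutoff $\chi$ equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. By Fourier expansion, every $\varphi\in\mathcal B_k(r,z)$ can be written as
$$
\varphi=\sum_{l\in\mathbb Z^2}c_l\,\varphi_l,\qquad\varphi_l(x):=\chi\Big(\frac{x-z}r\Big)e^{i\pi l\cdot(x-z)/(2r)},\qquad|c_l|\le C\langle l\rangle^{-k},\tag{4.1}
$$
where $\langle l\rangle:=1+|l|$. Theorem 4.2 gives $\|\nu(\varphi_l)\|_p\le C\langle l\rangle^3$. Summing over $l$ bounds $\mathsf M$. Applying Theorem 4.2 to a bump function of radius $2r_J$ bounds $\mathsf n$. Thus, for $r_J\le r\le r_0$ and $\operatorname{dist}(z,K)\le50r_0$,
$$
\|\mathsf M(r,z)\|_p+\|\mathsf n(z)\|_p\le C.\tag{4.2}
$$

**Kernels.** Say that a smooth kernel $k(x,y)$ is *of scale $r$* if $r^{|\alpha|+|\alpha'|}|\partial_x^\alpha\partial_y^{\alpha'}k|\le C$ for $|\alpha|,|\alpha'|\le9$. Take a partition of unity subordinate to the discs $B(z,r)$, $z\in r\mathbb Z^2$. Applying the definition of $\mathsf M_H$ in each variable gives, for $E,E'\in\{H,H^c\}$,
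$$
\Big|\iint_{E\times E'}k\,d\nu\,d\nu\Big|\le C\sum_{(z,z')}\mathsf M_H(r,z)\,\mathsf M_H(r,z').\tag{4.3}
$$
The sum runs over the pairs for which $B(z,r)\times B(z',r)$ meets $\operatorname{supp}k\cap(E\times E')$. We also use two variants:

- Without the cut, (4.3) holds with $\mathsf M$, and six derivatives in each variable suffice.
- For a kernel that is merely bounded, it holds with $r=r_J$ and with $\mathsf n$ in place of $\mathsf M_H$.

In every application, each $z$ is paired with boundedly many $z'$ and conversely. The right side is then bounded by a sum of squares.

**Decomposition of $g$.** Let $0\le\kappa\le1$ be smooth and radial, equal to $1$ near $0$ and supported in $B(0,1)$. Define
$$
g_j(x):=\int_{r_{j+1}}^{r_j}\kappa(x/r)\frac{dr}r,\qquad g^{\rm sh}(x):=\int_0^{r_J}\kappa(x/r)\frac{dr}r,
$$
$$
g^{\rm in}:=g^{\rm sh}+\sum_{0\le j<J}g_j,\qquad g^{\rm out}:=g-g^{\rm in}.
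$$
These functions have the following properties.

- The kernel $g_j(x-y)$ is of scale $r_j$ and vanishes for $|x-y|\ge r_j$.
- We have $0\le g^{\rm sh}(x)\le\log_+(r_J/|x|)$, and $|\nabla^kg^{\rm sh}(x)|\le C|x|^{-k}$ for $k=1,2$.
- We have $\nabla g^{\rm in}=\kappa(\cdot/r_0)\nabla g$. So $g^{\rm out}$ is smooth, and it equals $g$ outside $B(0,r_0)$.

By Lemma 3.1(b) and (c),
$$
\Theta:=\max_{1\le|\alpha|\le10}\ \sup_K|\partial^\alpha g^{\rm out}*\nu|\qquad\text{satisfies}\qquad\|\Theta\|_p\le C\sqrt N.\tag{4.4}
$$
Finally, set
$$
Q:=\Theta^2+\sum_{j=0}^J\sum_{z\in\mathcal Z_j}\mathsf M(r_j,z)^2+\sum_{z\in\mathcal Z_J}\mathsf n(z)^2,
$$
$$
R:=\sum_{j=0}^Jr_j\sum_{z\in\mathcal Z_j}\mathsf M(r_j,z)^2+r_J\sum_{z\in\mathcal Z_J}\mathsf n(z)^2 .
$$
By (4.2) and (4.4), $\|Q\|_p\le CN$ and $\|R\|_p\le C\sqrt N$. Since $\mathsf n\ge1$, also $R\ge c\sqrt N$.

### 4.2. The cost of cutting along a random line

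Let $e_\theta:=(\cos\theta,\sin\theta)$ and $H_{\theta,b}:=\{x:x\cdot e_\theta>b\}$. Fix $b_0$ with $K\subset B(0,b_0)$, and write $dH:=d\theta\,db$ on $[0,2\pi]\times[-b_0,b_0]$. Put
$$
\mathcal Z_j^H:=\{z\in\mathcal Z_j:\operatorname{dist}(z,\partial H)\le10r_j\},\qquad\lambda_H(y):=\log_+\frac{r_J}{\operatorname{dist}(y,\partial H)},
$$
$$
B_H:=R+\sum_{j=0}^J\sum_{z\in\mathcal Z_j^H}\mathsf M_H(r_j,z)^2+\sum_{z\in\mathcal Z_J^H}\mathsf n(z)^3+\sum_{i:\,\operatorname{dist}(x_i,K)\le r_0}\lambda_H(x_i)^2 .
$$
For $H=\mathbb R^2$ we have $B_H=R$.

**Lemma 4.3.** $\big\|\int B_H\,dH\big\|_p\le C\sqrt N\log N$.

*Proof.* The lines passing within $10r_J$ of a point have measure $Cr_J$, and $\int\lambda_H(y)^2\,dH\le Cr_J$. So the last two sums contribute $O(Nr_J)=O(\sqrt N)$. Since $|\mathcal Z_j|\le Cr_j^{-2}$, it remains to show that for $z\in\mathcal Z_j$ and $r=r_j$,
$$
\Big\|\int_{\operatorname{dist}(z,\partial H)\le10r}\mathsf M_H(r,z)^2\,dH\Big\|_p\le C\,r^2/r_J .\tag{4.5}
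$$

Translate so that $z=0$. By (4.1) and the Cauchy–Schwarz inequality,
$$
\mathsf M_H(r,0)^2\le C\,\mathsf M(r,0)^2+C\sum_l\langle l\rangle^{-15}\,|\nu(\mathbf 1_H\varphi_l)|^2 .
$$
The first term contributes $O(r)$.

For the second we use Crofton's formula, as in discrepancy theory [Ale90]. We have $\int_0^{2\pi}\min(x\cdot e_\theta,y\cdot e_\theta)\,d\theta=-2|x-y|$, and therefore
$$
\int_0^{2\pi}\!\!\int_{-10r}^{10r}|\nu(\mathbf 1_{H_{\theta,b}}\varphi_l)|^2\,db\,d\theta=\iint\big(20\pi r-2|x-y|\big)\,\varphi_l(x)\overline{\varphi_l(y)}\,d\nu\,d\nu .
$$
With $\kappa_i:=\kappa((x-y)/r_i)$, insert the decomposition
$$
1=(1-\kappa_j)+\sum_{j\le i<J}(\kappa_i-\kappa_{i+1})+\kappa_J
$$
in front of $|x-y|$.

The piece with index $i$ is $r_i\langle l\rangle^{12}$ times a kernel of scale $r_i$, counting six derivatives in each variable. It involves $O((r/r_i)^2)$ pairs of discs. By (4.2) and (4.3), its $L^p$ norm is at most $C\langle l\rangle^{12}r^2/r_i$.

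The constant term and the piece $1-\kappa_j$ obey the same bound with $i=j$. The piece $\kappa_J$ is bounded by $r_J$, and contributes $Cr^2/r_J$. Summing over $i$, and using $\sum\langle l\rangle^{-3}<\infty$, gives (4.5). $\square$

### 4.3. The slip inequality

For a bounded matrix field $a$ supported in $K$, define the *stress*
$$
\mathcal T[a]:=\frac12\iint_{\ne}\nabla g^{\rm in}(x-y)\cdot a(x)(x-y)\,d\nu(x)\,d\nu(y).
$$
Its kernel is bounded. Since $\nabla g^{\rm in}(x-y)$ is parallel to $x-y$, it depends only on the symmetric part of $a$.

Let $v$ be a smooth field supported in $K$, tangent to $\partial H$, with $\operatorname{div}(\rho v)=0$. Its flow $\Phi_s$ preserves $\mu$, $K$ and $H$. The *slip* is the bijection
$$
S_s:=\Phi_s\ \text{ on }H,\qquad S_s:=\mathrm{id}\ \text{ on }H^c .
$$
It preserves $\mu$, but is in general discontinuous across $\partial H$. Choose $s_0\le1$ such that $\Phi_s$ is $2$-Lipschitz for $|s|\le s_0$. The constants below depend on $v$ only through bounds on finitely many derivatives.

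**Proposition 4.4.** *For $|s|\le s_0$, almost surely,*
$$
\big|F((S_s)_\#\nu)-F(\nu)-s\,\mathcal T[\mathbf 1_H\nabla v]\big|\le C(s^2Q+B_H).
$$

*Proof.* We split $g=g^{\rm in}+g^{\rm out}$. For $g^{\rm in}$, pairs in $H^c\times H^c$ contribute nothing.

*Step 1: $g^{\rm in}$ on $H\times H$.* For $\gamma=g_j$ or $\gamma=g^{\rm sh}$, the kernel to be estimated is
$$
\gamma(\Phi_sx-\Phi_sy)-\gamma(x-y)-s\,\nabla\gamma(x-y)\cdot\nabla v(x)(x-y).
$$
By Taylor's formula it equals
$$
\int_0^s(s-u)\,\partial_u^2\big[\gamma(\Phi_ux-\Phi_uy)\big]\,du+s\,\nabla\gamma(x-y)\cdot\big[v(x)-v(y)-\nabla v(x)(x-y)\big].
$$
It vanishes unless $x$ or $y$ lies in $K$.

In the first term, each derivative falling on $\gamma$ comes with an increment of a smooth field between $x$ and $y$. In the second, the bracket is $O(|x-y|^2)$. So for $\gamma=g_j$ the kernel is $s^2+|s|r_j$ times a kernel of scale $r_j$. It is supported in $|x-y|\le2r_j$ and vanishes on the diagonal. For $\gamma=g^{\rm sh}$ it is bounded by $C(s^2+|s|r_J)\mathbf 1_{|x-y|\le2r_J}$.

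By (4.3), the total is at most
$$
C\sum_j(s^2+|s|r_j)\sum_{z\in\mathcal Z_j}\mathsf M_H(r_j,z)^2+C(s^2+|s|r_J)\sum_{z\in\mathcal Z_J}\mathsf n(z)^2 .
$$
The terms with $z\in\mathcal Z_j^H$ are bounded by $CB_H$. For the others, $\mathsf M_H\le\mathsf M$. This gives $C(s^2Q+B_H)$.

*Step 2: $g^{\rm in}$ across the cut.* For $x\in H$ and $y\in H^c$, the kernel is now
$$
\gamma(\Phi_sx-y)-\gamma(x-y)-\frac s2\,\nabla\gamma(x-y)\cdot\nabla v(x)(x-y).
$$
It vanishes unless $x\in K$.

For $\gamma=g_j$ it is of scale $r_j$. On its support, $y$ lies within $r_j$ of $x$ or of $\Phi_sx$, and both of these points are on the other side of $\partial H$. Since $\Phi_s$ preserves $\partial H$, both $x$ and $y$ lie within $2r_j$ of it. So (4.3) involves only points of $\mathcal Z_j^H$, and the sum over $j$ is at most $CB_H$.

For $\gamma=g^{\rm sh}$, the third term is bounded by $C\mathbf 1_{|x-y|\le r_J}$ and contributes at most $C\sum_{\mathcal Z_J^H}\mathsf n^2$. For the first two terms, let $u\in\{0,s\}$. Since $\Phi_ux$ and $y$ are separated by $\partial H$,
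$$
0\le g^{\rm sh}(\Phi_ux-y)\le\lambda_H(y)\,\mathbf 1_{|\Phi_ux-y|\le r_J}.
$$
Put $\omega(y):=|\nu|\big(\{x\in K\cap H:|\Phi_ux-y|\le r_J\}\big)$. The contribution is at most
$$
\int_{H^c}\lambda_H\,\omega\,d|\nu|\le\int_{\operatorname{dist}(y,K)\le r_0}\lambda_H^2\,d|\nu|+\int_{H^c}\omega^2\,d|\nu| .
$$
The first integral is at most the last sum in $B_H$ plus $CNr_J$, and $Nr_J\le CR$. The second is at most $C\sum\mathsf n(z)^2\mathsf n(z')$ over paired points of $\mathcal Z_J^H$, hence at most $C\sum_{\mathcal Z_J^H}\mathsf n^3$. The total is at most $CB_H$.

*Step 3: $g^{\rm out}$.* Let $U_s:=g^{\rm out}*(S_s)_\#\nu$ and $\mathsf m:=\sum_{z\in\mathcal Z_0}\mathsf M_H(r_0,z)$. Then $\mathsf m^2\le CB_H$. We have
$$
U_s(x)-U_0(x)=\int_H\big[g^{\rm out}(x-\Phi_sy)-g^{\rm out}(x-y)\big]\,d\nu(y),
$$
and the integrand is smooth and supported in $y\in K$. So the derivatives of $U_s$ of orders $1$ to $10$ are bounded on $K$ by $C(\Theta+\mathsf m)$.

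The $s$-derivative of the $g^{\rm out}$ part of the energy is $\int_H(v\cdot\nabla U_s)\circ\Phi_s\,d\nu$, which is at most $C\mathsf m(\Theta+\mathsf m)$ in absolute value. The total change is thus at most
$$
C|s|\,\mathsf m\,(\Theta+\mathsf m)\le C(s^2\Theta^2+\mathsf m^2)\le C(s^2Q+B_H).\qquad\square
$$

**Corollary 4.5.** *For $0<s\le s_0$,*
$$
\big|\mathcal T[\mathbf 1_H\nabla v]\big|\le C\big(sQ+s^{-1}B_H+s^{-1}W\big),
$$
*where $W=W(H,v,s)\ge0$ satisfies $\mathbf Ee^W\le3$.*

*Proof.* Apply $S_s$ to every particle in the integral defining $Z$. This leaves $\sum\zeta(x_i)$ unchanged and replaces $\nu$ by $(S_s)_\#\nu$. Since $\Phi_s$ preserves $\mu$ and $H$, the logarithm of the Jacobian is
$$
\sum_i\mathbf 1_H(x_i)\log\frac{\rho(x_i)}{\rho(\Phi_sx_i)}=\nu\Big(\mathbf 1_H\log\frac\rho{\rho\circ\Phi_s}\Big),
$$
where the logarithm is understood to be zero outside $K$. In absolute value this is at most $C\mathsf m\le CB_H$.

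By (3.1) and Proposition 4.4, applied to $s$ and to $-s$,
$$
\mathbf E\exp\big(\pm\beta s\,\mathcal T[\mathbf 1_H\nabla v]-C(s^2Q+B_H)\big)\le1 .
$$
Take $W:=\big(\beta s|\mathcal T[\mathbf 1_H\nabla v]|-C(s^2Q+B_H)\big)_+$. $\square$

### 4.4. Slips generate every shear

**Proposition 4.6.** *Let $a$ be a smooth, symmetric, traceless matrix field supported in $K$. Then*
$$
\|\mathcal T[a]\|_p\le CN^{3/4}(\log N)^{1/2}.
$$

*Proof.* Write $e_\theta^\perp:=(-\sin\theta,\cos\theta)$ and $\nabla^\perp:=(-\partial_2,\partial_1)$. For $H=H_{\theta,b}$, define
$$
c_\theta:=\frac2\pi\,\rho\ e_\theta^\perp\cdot a\,e_\theta,\qquad v_H:=\frac1\rho\,\nabla^\perp\big[(x\cdot e_\theta-b)\,c_\theta(x)\big].
$$
Then $\operatorname{div}(\rho v_H)=0$. On $\partial H$ we have $v_H=\rho^{-1}c_\theta\,e_\theta^\perp$, which is tangent to $\partial H$. These fields are bounded in every $C^k$, uniformly for $|b|\le b_0$.

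The average of the slip fields,
$$
\bar v:=\int\mathbf 1_H\,v_H\,dH=\frac1\rho\,\nabla^\perp\int_0^{2\pi}\frac12(x\cdot e_\theta+b_0)^2\,c_\theta(x)\,d\theta,
$$
is smooth and satisfies $\operatorname{div}(\rho\bar v)=0$. Differentiating $\bar v(x)=\int_0^{2\pi}\!\int_{-b_0}^{x\cdot e_\theta}v_H(x)\,db\,d\theta$ gives
$$
\nabla\bar v=\int\mathbf 1_H\nabla v_H\,dH+\int_0^{2\pi}\frac{c_\theta}\rho\ e_\theta^\perp\otimes e_\theta\,d\theta .
$$

The symmetric part of the last integral is $a$. Indeed, $e_\theta^\perp\cdot ae_\theta=-a_{11}\sin2\theta+a_{12}\cos2\theta$, and
$$
\operatorname{sym}(e_\theta^\perp\otimes e_\theta)=\frac12\begin{pmatrix}-\sin2\theta&\cos2\theta\\ \cos2\theta&\sin2\theta\end{pmatrix}.
$$
By Fubini's theorem,
$$
\mathcal T[a]=\mathcal T[\nabla\bar v]-\int\mathcal T[\mathbf 1_H\nabla v_H]\,dH .
$$
Apply Corollary 4.5 to $(\mathbb R^2,\bar v)$ and to each $(H,v_H)$. Minkowski's inequality and Lemma 4.3 give
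$$
\|\mathcal T[a]\|_p\le C\big(sN+s^{-1}\sqrt N\log N\big).
$$
Choose $s=N^{-1/4}(\log N)^{1/2}$. $\square$

*Proof of Theorem 4.1.* Split $A[\psi]=A^{\rm in}+A^{\rm out}$ according to $g=g^{\rm in}+g^{\rm out}$. Since $A^{\rm out}=\nu(\psi\cdot\nabla g^{\rm out}*\nu)$, (4.2) and (4.4) give
$$
\|A^{\rm out}\|_p\le C\sqrt N.\tag{4.6}
$$

The difference $A^{\rm in}-\mathcal T[\nabla\psi]$ has kernel
$$
\tfrac12\nabla g^{\rm in}(x-y)\cdot\big[\psi(x)-\psi(y)-\nabla\psi(x)(x-y)\big].
$$
As in Step 1 above, it is at most $CR$ in absolute value.

Write the symmetric part of $\nabla\psi$ as $\frac12(\operatorname{div}\psi)\mathrm{Id}+a$, with $a$ traceless. Restoring the diagonal in the trace part gives
$$
\mathcal T\big[\tfrac12(\operatorname{div}\psi)\mathrm{Id}\big]=\frac14\sum_i\operatorname{div}\psi(x_i)-\frac14\iint\kappa\Big(\frac{x-y}{r_0}\Big)\operatorname{div}\psi(x)\,d\nu\,d\nu .
$$
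The last term is $O(1)$ in $L^p$ by (4.2) and (4.3). Therefore, in $L^p$,
$$
Y=\Big(\frac1\beta-\frac14\Big)\frac1N\sum_i\operatorname{div}\psi(x_i)-\frac1N\mathcal T[a]+O(N^{-1/2}).
$$
Finally, $\int\operatorname{div}\psi\,d\mu=\frac1{2\pi}\int\Delta\xi\log\Delta V$ and $\|\nu(\operatorname{div}\psi)\|_p\le C$. Proposition 4.6 completes the proof. $\square$

## 5. Proofs of the main results

### 5.1. Proof of Theorem 1.1

Theorem 3.3 and Lemma 2.2 give
$$
\mathbf{TV}(X,\,m+\sigma G)\le C\big(N^{-1}+\mathbf E|Y-m|\big),
$$
$$
\mathbf{TV}(X-\mathbf EX,\,\sigma G)\le C\big(N^{-1}+\operatorname{Var}Y\big).\tag{5.1}
$$
Since $\operatorname{Var}X=\sigma^2+\operatorname{Var}Y+O(1/N)$, the centered Gaussians with variances $\operatorname{Var}X$ and $\sigma^2+\operatorname{Var}Y$ are at distance $O(1/N)$. So the left side of (1.3) is at most $C(N^{-1}+\mathbf E|Y-\mathbf EY|^3)$. The three bounds now follow from Theorem 4.1 with $p=3$. $\square$

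### 5.2. Proof of Theorem 1.2

A subscript $t$ refers to the potential $V_t$. Put $S:=\sum_i\xi(x_i)$ and $y(t):=\mathbf E_tY_t$. By Theorem 3.3, $y$ is bounded uniformly in $t$ and $N$, and
$$
M(t):=\mathbf E_tS=N\int\xi\,d\mu-\beta N\sigma^2t+y(t).
$$
Also $M'(t)=-\beta N\operatorname{Var}_tS$. Using Theorem 3.3 again,
$$
-\frac{y'(t)}{\beta N}=\operatorname{Var}_tS-\sigma^2=\operatorname{Var}_tY_t+O(1/N).\tag{5.2}
$$

*Upper bound.* Integrating (5.2) gives $\int_{-t_0}^{t_0}\operatorname{Var}_tY_t\,dt\le C/N$. We conclude by (5.1), which is uniform in $t$.

*Lower bound.* Let $h:=1/(\beta N)$, so that $\mathbf P_{t+h}$ is proportional to $e^{-S}\mathbf P_t$. Put $\delta:=y(t+h)-y(t)$, which is bounded. We claim that
$$
|y(t+h)-y(t)|\le C\big(d_N(t)+d_N(t+h)\big).\tag{5.3}
$$
We may assume that both distances are small. Let $U:=S-M(t)+\sigma^2$. Then
$$
\frac{\mathbf P_{t+h}(0\le U<1)}{\mathbf P_{t+h}(-1\le U<0)}=\frac{\mathbf E_t[e^{-U}\mathbf 1_{0\le U<1}]}{\mathbf E_t[e^{-U}\mathbf 1_{-1\le U<0}]} .
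$$

Under $\mathbf P_t$, the variable $U$ is within $d_N(t)$ of $\sigma^2+\sigma G$. The density of the latter, multiplied by $e^{-u}$, is even. So the right side equals $1+O(d_N(t))$.

Under $\mathbf P_{t+h}$, the variable $U$ has mean $\delta$ and is within $d_N(t+h)$ of $\delta+\sigma G$. So the left side equals $\Psi(\delta)+O(d_N(t+h))$, where
$$
\Psi(\delta):=\frac{\mathbf P(0\le\delta+\sigma G<1)}{\mathbf P(-1\le\delta+\sigma G<0)} .
$$
We have $\Psi(0)=1$. Moreover $\Psi'>0$, because $\sigma^2(\log\Psi)'$ is the difference between the conditional means of $\delta+\sigma G$ on $[0,1)$ and on $[-1,0)$. Since $\delta$ is bounded, (5.3) follows.

Integrating (5.3) over $[a,b-h]$ gives
$$
\Big|\int_{b-h}^by-\int_a^{a+h}y\Big|\le C\int_a^bd_N .\tag{5.4}
$$
By Theorem 4.1, $y(t)\to m_t$ for each fixed $t$. By (5.2), $y(t)-Ct$ is nonincreasing. Since $m_t$ is continuous in $t$, the convergence is uniform.

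The left side of (5.4) is therefore $h\,(|m_b-m_a|+o(1))$, where
$$
m_b-m_a=\frac1{2\pi}\Big(\frac1\beta-\frac14\Big)\int_a^b\!\!\int\frac{(\Delta\xi)^2}{\Delta V_t}\,dx\,dt .
$$
The inner integral is bounded below, which proves the lower bound. $\square$

### 5.3. Proof of Theorem 1.3

**Lemma 5.1.** *If $0<\beta\le2$, every bounded symmetric function $f$ of the particles satisfies*
$$
\operatorname{Var}f\le N\,\mathbf E\operatorname{Var}(f\mid x_1,\dots,x_{N-1}).
$$

*Proof.* We first show that
$$
\operatorname{Cov}\big(h(x_1),h(x_2)\big)\le0\tag{5.5}
$$
for every square integrable $h$, under every probability measure on $k\ge2$ particles with density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_i\pi(x_i)$, where $\pi>0$ almost everywhere. This class is stable under conditioning on particles. It suffices to treat bounded $h$.

Let $k=2$. The kernel $|x-y|^\beta$ is conditionally negative definite [Sch38]. So the form $(h,h')\mapsto\mathbf E[h(x_1)h'(x_2)]$ is negative semidefinite on a hyperplane. It is positive at $h=h'=1$. Hence it is negative semidefinite on the functions orthogonal to $1$ for this form, which are the centered functions. This is (5.5).

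For $k\ge3$, let $T$ be the self-adjoint Markov operator $Th(x_2):=\mathbf E[h(x_1)\mid x_2]$. Condition on $x_3$ and use the case $k-1$. For centered $h$, this gives $\langle h,Th\rangle\le\|Th\|^2$. So the spectrum of $T$ on centered functions lies in $[-1,0]\cup\{1\}$. If $1$ belonged to it, it would be an eigenvalue, with a nonzero centered $h$ satisfying $h(x_1)=h(x_2)$ almost surely. This is impossible because the two-particle density is positive almost everywhere. Thus (5.5) holds.

Now let $f_k:=\mathbf E[f\mid x_1,\dots,x_k]$ and $\delta_k:=\mathbf E(f_k-f_{k-1})^2$. Given $x_1,\dots,x_{k-1}$, write $f_k-f_{k-1}=h(x_k)$, which is centered. The variable $f_{k+1}-f_{k-1}$ is symmetric in $(x_k,x_{k+1})$. By the Cauchy–Schwarz inequality and (5.5),
$$
2\delta_k=\mathbf E\big[(f_{k+1}-f_{k-1})(h(x_k)+h(x_{k+1}))\big]\le\sqrt{\delta_k+\delta_{k+1}}\,\sqrt{2\delta_k}.
$$
So $\delta_k\le\delta_{k+1}$, and $\operatorname{Var}f=\sum_k\delta_k\le N\delta_N$. $\square$

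Apply the lemma to $f=A^{\rm in}$. This variable differs from a function of $x_1,\dots,x_{N-1}$ by $\alpha(x_N)$, where
$$
\alpha(x):=\int_{y\ne x}(\psi(x)-\psi(y))\cdot\nabla g^{\rm in}(x-y)\,d\nu(y).
$$
Hence $\operatorname{Var}A^{\rm in}\le\mathbf E\sum_i\alpha(x_i)^2$.

The function $\alpha$ vanishes outside the $r_0$-neighborhood of $K$. Decomposing $g^{\rm in}$ into scales, for $z\in\mathcal Z_J$,
$$
\sup_{B(z,r_J)}|\alpha|\le C\sum_{j<J}\ \sum_{z'\in\mathcal Z_j,\ |z'-z|\le3r_j}\mathsf M(r_j,z')+C\sum_{z'\in\mathcal Z_J,\ |z'-z|\le3r_J}\mathsf n(z').
$$
By (4.2), the right side is $O(\log N)$ in $L^4$. Therefore
$$
\operatorname{Var}A^{\rm in}\le\sum_{z\in\mathcal Z_J}\|\mathsf n(z)\|_2\,\Big\|\sup_{B(z,r_J)}|\alpha|\Big\|_4^2\le CN(\log N)^2 .
$$
Together with (4.6) and $\|\nu(\operatorname{div}\psi)\|_2\le C$, this gives $\operatorname{Var}Y\le C(\log N)^2/N$. We conclude by (5.1). $\square$

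### 5.4. Proof of Theorem 1.4

Pass to the coordinates $(x-z_N)/\ell$. Let $K:=\operatorname{supp}\xi$ and $r_0:=1$. The energy $F$ changes by a constant, and the background now has density $N_\ell\,\rho(z_N+\ell\,\cdot)$. On $K'$ we have $\zeta=0$, and $\rho(z_N+\ell\,\cdot)$ is bounded below and bounded in every $C^k$, uniformly in $N$.

Theorem 4.2 is scale invariant. It therefore holds in the new coordinates for $\Lambda N_\ell^{-1/2}\le r\le c/\ell$, and so does (4.2).

We repeat Sections 3.3, 4, 5.1 and 5.3 with $N_\ell$ in place of $N$. Lemma 5.1 is applied with the true particle number, and again gives $\operatorname{Var}A^{\rm in}\le\mathbf E\sum_i\alpha(x_i)^2$. Whenever a sum over particles was bounded by their total number, the summand was supported in the $r_0$-neighborhood of $K$. By (4.2), that set contains $O(N_\ell)$ particles in every $L^p$. The global energy entered only through (4.4) and (3.2), so it remains to check these with $N_\ell$.

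*The bound (4.4).* Extend the definitions of $r_j$ and $g_j$ to negative $j$, and write
$$
g^{\rm out}=\sum_{-J'\le j<0}g_j+g^{\rm far},
$$
where $r_{-J'}$ is a small constant multiple of $1/\ell$. For $1\le|\alpha|\le10$,
$$
\sup_K|\partial^\alpha g_j*\nu|\le Cr_j^{-1}\,\mathsf M(Cr_j,0),
$$
and these bounds are summable in $L^p$. Lemma 3.1(b), applied in the original coordinates, gives $\sup_K|\partial^\alpha g^{\rm far}*\nu|\le C\ell\sqrt{\mathcal E}$. Hence $\|\Theta\|_p\le C\sqrt{N_\ell}$, and so $\|Q\|_p\le CN_\ell$.

*The bound (3.2).* Let $k\in\{1,2\}$, and split $q_w^k$ by means of
$$
1=(1-\kappa_0)+\sum_{0\le j<J}(\kappa_j-\kappa_{j+1})+\kappa_J .
$$
The middle pieces are of scale $r_j$, and the last piece is bounded with range $r_J$. By (4.3) they contribute at most $CQ$.

In the first piece, $(1-\kappa_0)(x-y)^{-k}$ differs from a multiple of $\partial^kg^{\rm out}(x-y)$ by a smooth function of $x-y$ with compact support. Here $\partial$ is the complex derivative. Expand $(w(x)-w(y))^k$. Each resulting term is either a compactly supported kernel of scale $1$, or a multiple of $\nu(w^k\,\partial^kg^{\rm out}*\nu)$. Both are at most $CQ$ in absolute value.

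Thus $|\iint_{\ne}q_w^k\,d\nu\,d\nu|\le CQ$, which gives (3.2) with $N_\ell$. $\square$

## References

[Ale90] R. Alexander, *Geometric methods in the study of irregularities of distribution*, Combinatorica 10 (1990).

[AHM15] Y. Ameur, H. Hedenmalm, N. Makarov, *Random normal matrices and Ward identities*, Ann. Probab. 43 (2015).

[ALOV19] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, *Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid*, STOC 2019.

[AHMP24] J. Angst, R. Herry, D. Malicet, G. Poly, *Sharp total variation rates of convergence for fluctuations of linear statistics of β-ensembles*, arXiv:2403.17211.

[AS21] S. Armstrong, S. Serfaty, *Local laws and rigidity for Coulomb gases at any temperature*, Ann. Probab. 49 (2021).

[Ast94] K. Astala, *Area distortion of quasiconformal mappings*, Acta Math. 173 (1994).

[BBNY19] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, *The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem*, Adv. Theor. Math. Phys. 23 (2019).

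[BLS26] P. Bourgade, P. Le Doussal, G. Schehr, *Linear statistics in the Coulomb gas: cumulants beyond rotational invariance*, arXiv:2610.33659.

[BL26] J. Boursier, T. Leblé, *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.

[GG98] S. Ghirlanda, F. Guerra, *General properties of overlap probability distributions in disordered spin systems*, J. Phys. A 31 (1998).

[Gri21] A. A. Griffith, *The phenomena of rupture and flow in solids*, Philos. Trans. Roy. Soc. A 221 (1921).

[LLW19] G. Lambert, M. Ledoux, C. Webb, *Quantitative normal approximation of linear statistics of β-ensembles*, Ann. Probab. 47 (2019).

[LS18] T. Leblé, S. Serfaty, *Fluctuations of two dimensional Coulomb gases*, Geom. Funct. Anal. 28 (2018).

[LZ21] T. Leblé, O. Zeitouni, *A local CLT for linear statistics of 2D Coulomb gases*, arXiv:2005.12163.

[NNP16] I. Nourdin, D. Nualart, G. Peccati, *Quantitative stable limit theorems on the Wiener space*, Ann. Probab. 44 (2016).

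[Opp18] I. Oppenheim, *Local spectral expansion approach to high dimensional expanders, part I*, Discrete Comput. Geom. 59 (2018).

[RV07] B. Rider, B. Virág, *The noise in the circular law and the Gaussian free field*, Int. Math. Res. Not. (2007).

[RS24] M. Rosenzweig, S. Serfaty, *Sharp commutator estimates of all order for Coulomb and Riesz modulated energies*, arXiv:2407.15650.

[Sch38] I. J. Schoenberg, *Metric spaces and positive definite functions*, Trans. Amer. Math. Soc. 44 (1938).

[Ser23] S. Serfaty, *Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature*, Ann. Inst. H. Poincaré Probab. Statist. 59 (2023), 1074–1142.

[Zha26] A. Zhang, *Almost-optimal CLT for GβE via Lorentzian polynomials*, arXiv:2610.24211.
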